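\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{kor}[theorem]{Corollary}
\newtheorem{ddd}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\CF}{\Omega^{CF}}
\newcommand{\Kind}{K_3^{ind}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\inte}{\operatorname{int}}

\title{Conformal cobordism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

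\begin{abstract}
We classify closed conformally flat manifolds of dimension $n\ge 3$ up to
conformally flat cobordisms with umbilic boundary. We show that this notion of
cobordism is an equivalence relation. The resulting group is the bordism group
of manifolds with a flat orthogonal connection on the stable tangent bundle.

In dimension three the group is $\Q/\Z\oplus(\Kind(\R)\otimes\Q)$, and the
$\eta$-invariant detects its torsion. A closed hyperbolic $3$-manifold bounds
if and only if its $\eta$-invariant is an integer and complex conjugation
reverses the sign of its Bloch invariant. The $\eta$-invariant alone classifies
conformally flat $3$-manifolds up to cobordism if and only if volume and Dehn
invariant classify polytopes in $S^3$ up to scissors congruence. In every
dimension $n\ge4$ the group has uncountable rank.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

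\subsection{The main results}

\subsubsection{}
This paper determines which closed conformally flat manifolds bound conformally
flat manifolds. All manifolds are smooth and oriented, and they need not be
connected. The following notion is due to Dai \cite{Dai}.

\begin{ddd}
Two closed conformally flat $n$-manifolds $M_0,M_1$ are conformally cobordant if
there is a compact conformally flat manifold with totally umbilic boundary whose
boundary is conformally isomorphic to $M_0\sqcup -M_1$. A manifold bounds
conformally if it is conformally cobordant to the empty manifold.
\end{ddd}

The known obstruction is spectral. For $n=4k-1$ let $\eta(M)$ be the
$\eta$-invariant of the odd signature operator. We normalize it so that the
signature theorem of \cite{APS} reads $\sign(W)=\int_WL_k-\eta(\partial W)$.
This is one half of the invariant used in \cite{Dai}. If $M$ bounds conformally,
then $\eta(M)\in\Z$ \cite{Dai}.

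Dai left open whether conformal cobordism is an equivalence relation. The
difficulty is reflexivity, since $M\times[0,1]$ is usually not conformally flat.
For hyperbolic $M$ it is, so hyperbolic manifolds form a conformal cobordism
group $\CF_n(H)$, and Dai asked how to compute it.

\subsubsection{}
Let $SO^\delta$ be the stable special orthogonal group with the discrete
topology. Let $\Omega_n(SO^\delta)$ be the bordism group of closed $n$-manifolds
with a stable isomorphism between the tangent bundle and a flat oriented
orthogonal bundle. Our first result treats all conformally flat manifolds at
once.

\begin{theorem}\label{main}
For $n\ge3$, conformal cobordism is an equivalence relation on closed
conformally flat $n$-manifolds. The equivalence classes form an abelian group
$\CF_n$ under disjoint union. There is a canonical isomorphism
$$\CF_n\cong\Omega_n(SO^\delta)$$
which preserves the underlying oriented bordism class. In particular,
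$\CF_n\otimes\Q\cong H_n(SO^\delta;\Q)$.
\end{theorem}

The group $\CF_n(H)$ is the subgroup of $\CF_n$ formed by the classes of
hyperbolic manifolds. Thus Theorem \ref{main} provides a complete invariant for
it.

\subsubsection{}
In dimension three the answer can be made explicit. The holonomy
$\pi_1(M)\to SO^+(4,1)\subset SL(\C)$ of a conformally flat $3$-manifold maps
the fundamental class to $H_3(SL(\C)^\delta;\Q)\cong K_3(\C)\otimes\Q$. Let
$\beta(M)$ be its image in the indecomposable quotient $\Kind(\C)\otimes\Q$. We
use a superscript $+$ for the invariants under complex conjugation, so that
$\Kind(\C)^+\otimes\Q\cong\Kind(\R)\otimes\Q$.

\begin{theorem}\label{three}
The map $\beta\colon\CF_3\to\Kind(\C)^+\otimes\Q$ is surjective, and $\eta$
modulo $\Z$ maps its kernel isomorphically onto $\Q/\Z$. Hence
$$\CF_3\cong\Q/\Z\oplus(\Kind(\R)\otimes\Q)\ ,$$
and $M$ bounds conformally if and only if $\eta(M)\in\Z$ and $\beta(M)=0$.
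\end{theorem}

For a closed hyperbolic $3$-manifold let $b(M)\in\cB(\C)\otimes\Q$ denote its
Bloch invariant \cite{NY2}.

\begin{kor}\label{const}
\begin{enumerate}
\item A closed flat or spherical $3$-manifold bounds conformally if and only if
$\eta(M)\in\Z$.
\item A closed hyperbolic $3$-manifold bounds conformally if and only if
$\eta(M)\in\Z$ and $b(M)+\overline{b(M)}=0$.
\item The map $(\eta,b+\bar b)$ embeds $\CF_3(H)$ into
$\R/\Z\oplus(\cB(\C)\otimes\Q)$. The group $\CF_3(H)$ has countably infinite
rank.
\end{enumerate}
\end{kor}

\subsubsection{}
It is natural to ask whether $\eta$ is the only obstruction. In dimension three
this turns out to be the spherical form of Hilbert's third problem.

\begin{kor}\label{hilbert}
The following assertions are equivalent.
\begin{enumerate}
\item Every closed conformally flat $3$-manifold with $\eta(M)\in\Z$ bounds
conformally.
\item Any two polytopes in $S^3$ with the same volume and the same Dehn
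invariant are scissors congruent.
\end{enumerate}
\end{kor}

In higher dimensions the answer is negative. We also determine the oriented
bordism classes which contain conformally flat manifolds.

\begin{kor}\label{higher}
\begin{enumerate}
\item For $n\ge4$ the group $\CF_n$ has uncountable rank. For $n=4k-1\ge7$ the
same is true of the kernel of $\eta\colon\CF_n\to\R/\Z$.
\item A closed manifold of dimension at least three is oriented bordant to a
conformally flat manifold if and only if its Pontrjagin numbers vanish.
\end{enumerate}
\end{kor}

\subsubsection{}
Subsection \ref{short} sets up the language, and Subsection \ref{related}
discusses earlier work. Section \ref{closing} contains an auxiliary construction
of closed conformally flat manifolds from arithmetic hyperbolic manifolds. In
Section \ref{filling} we use it to replace a bundle-theoretic filling by a
geometric one. Theorem \ref{main} is proved in Section \ref{group}, and the
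remaining results in Section \ref{calc}.

\subsection{M\"obius structures and their bordism classes}\label{short}

\subsubsection{}
Let $G_m:=SO^+(m+1,1)$, considered as a discrete group. It acts on the sphere
$S^m$ of null lines in $\R^{m+1,1}$. A M\"obius structure on an $m$-manifold is
an atlas of orientation-preserving charts with values in $S^m$ whose coordinate
changes are locally given by elements of $G_m$. At a boundary point a chart is
an immersion of a half-ball. For $m\ge3$, Liouville's theorem identifies
M\"obius structures with conformally flat conformal classes.

We regard a flat $G_m$-bundle $E$ as an oriented and time-oriented flat Lorentz
vector bundle of rank $m+2$. Its null lines form a flat sphere bundle $S(E)$.

\begin{ddd}
A formal M\"obius structure on an $m$-manifold $W$ consists of a flat
$G_m$-bundle $E$, a section $s$ of $S(E)$, and an orientation-preserving
isomorphism $\alpha\colon TW\to s^*T^vS(E)$ with the vertical tangent bundle. It
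is holonomic where $\alpha$ is the covariant derivative of $s$.
\end{ddd}

Holonomic structures are the same as M\"obius structures. The charts are the
expressions for $s$ in flat local trivializations.

\subsubsection{}\label{unstable}
A future timelike section splits $E$ as $\R\oplus E^+$ and identifies $S(E)$
with the unit sphere bundle of $E^+$. Up to contractible choices, a pair
$(s,\alpha)$ is therefore an orientation-preserving isomorphism
$\R\oplus TW\cong E^+$. In particular, it gives a stable isomorphism between
$TW$ and $E$.

\subsubsection{}
Let $G$ be one of the groups $G_m$, $G_\infty:=\bigcup_mG_m$, or $SO^\delta$. We
write $\Omega_k(G)$ for the bordism group of triples $(M,E,\tau)$. Here $M$ is a
closed $k$-manifold, $E$ is a flat $G$-bundle, and $\tau$ is an
orientation-preserving stable isomorphism between $TM$ and $E$. The
Pontrjagin--Thom construction gives $\Omega_k(G)=\pi_k(MG)$, where $MG$ is the
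Thom spectrum of the virtual bundle $\operatorname{rk}(E)-E$ over $BG$. The Thom
isomorphism identifies $H_*(MG)$ with the group homology $H_*(G)$.

By \ref{unstable}, a closed $m$-manifold $W$ with a formal M\"obius structure
has a class $[W]\in\Omega_m(G_m)$. The isomorphism of Theorem \ref{main} will be
the composition
$$\CF_n\xrightarrow{\ M\mapsto[M]\ }\Omega_n(G_\infty)
\xleftarrow{\ \cong\ }\Omega_n(SO^\delta)\ .$$

\subsection{Related results}\label{related}

\subsubsection{}
Secondary invariants were used as obstructions to conformal immersions and
embeddings in \cite{CS} and \cite{APS}. Long and Reid \cite{LR} showed that
$\eta$ is integral for the totally geodesic boundary of a compact hyperbolic
$4$-manifold, and for the cusp section of a one-cusped one. Dai \cite{Dai}
placed both results in the conformal setting. Moroianu \cite{Mor} proved that
the integrality of $\eta$ does not require the boundary to be umbilic. These
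papers give necessary conditions for bounding. Our results give conditions which
are also sufficient.

\subsubsection{}
The closest existence theorem is due to Kapovich \cite{Kap}. He showed that
every closed spin $4$-manifold is a connected summand of a closed conformally
flat manifold. He constructs a M\"obius structure on a large part of the
manifold and closes it up with the help of a reflection group. Our proof has the
same two stages, but we need the second one in all dimensions and we need to
control bordism classes.

Section \ref{closing} combines several known ideas. Replacing cubes by pieces of
an arithmetic hyperbolic manifold through a fibre product is the method of
Charney and Davis \cite{CD}. Controlling geodesic hypersurfaces by congruence
conditions goes back to Millson \cite{Mil}. The permutations in \ref{walls} are
a one-dimensional case of the canonical completion of Haglund and Wise
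\cite{HW}. For the relation between convex hypersurfaces and M\"obius structures
see \cite{KP}. The zigzag in Section \ref{filling} is modelled on Po\'enaru's
treatment of regular homotopies in codimension one \cite{Poe}.

\subsubsection{}
The calculations rest on the work of Sah, Dupont and their collaborators on the
homology of Lie groups made discrete. We state what we need in Theorems
\ref{stab} and \ref{su2}. Neumann and Yang \cite{NY1} used the element
$b+\bar b$ to study the rationality of Chern--Simons invariants, and the
field-theoretic arguments in \ref{fields} follow theirs.

\section{Closing up immersed manifolds}\label{closing}

\subsection{Cubes}

\subsubsection{}
The goal of this section is the following auxiliary result.

\begin{prop}\label{embed}
Let $U$ be a compact manifold with boundary of dimension $d\ge3$, and let
$\phi\colon U\to\R^d$ be an orientation-preserving immersion. Then $U$, with the
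M\"obius structure induced by $\phi$, embeds into a closed M\"obius
$d$-manifold.
\end{prop}

We will construct an incomplete hyperbolic $(d+1)$-manifold and a closed locally
convex hypersurface in it. The hypersurface gets a M\"obius structure from its
Gauss map. It contains a copy of $U$ which is immersed in a large metric sphere.

\subsubsection{}\label{cubes}
Attach an open collar to $U$ and extend $\phi$ to an immersion of the resulting
manifold $U'$. We equip $\R^d$ with the maximum norm and $U'$ with the induced
length metric. After composing $\phi$ with a dilation and a translation we can
assume the following.
\begin{enumerate}
\item The closed $50$-neighbourhood of $U$ is compact, and its image lies in
$[0,N]^d$ for some integer $N$.
\item For every point $u$ of this neighbourhood, $\phi$ maps the ball of radius
$10$ around $u$ isometrically onto the ball of radius $10$ around $\phi(u)$.
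\end{enumerate}
A cube is a subset of $U'$ which $\phi$ maps isometrically onto a closed unit
cube with vertices in $\Z^d$. Let $U_0$ be the union of the cubes $Q$ with
$\dist(Q,U)\le5$. Let $\cQ$ be the finite set of cubes with
$5<\dist(Q,U)\le10$. The set $U_0$ is compact. The cubes through a point of
$U_0$ cover a neighbourhood of that point. Hence every frontier point of $U_0$
lies in a cube of $\cQ$.

\subsection{Walls in an arithmetic manifold}

\subsubsection{}
Let $\Bbbk:=\Q(\sqrt2)$. On $\R^{d+2}$ we consider the form
$q=-\sqrt2x_0^2+x_1^2+\dots+x_{d+1}^2$ with bilinear form
$\langle\ ,\ \rangle$. Let $\Hy$ be the future sheet of $\{q=-1\}$. For a vector
$a$ we put $\ell_a:=\langle a,\cdot\rangle$. On $\Hy$ we have
\begin{equation}\label{linear}
|\nabla\ell_a|^2=q(a)+\ell_a^2\ ,\qquad \Hess\ell_a=\ell_a\,g\ ,
\end{equation}
where $g$ is the hyperbolic metric. If $q(a)=1$, then $\ell_a$ is the hyperbolic
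sine of the signed distance to the hyperplane $\{\ell_a=0\}$.

Fix a spacelike subspace identified with Euclidean $\R^d$, and future null
vectors $v_0,v_\infty$ orthogonal to it with
$\langle v_0,v_\infty\rangle=-\frac12$. The null vectors
$v(y):=y+v_0+\|y\|_2^2v_\infty$ identify $\R^d$ conformally with the complement
of a point in $S^d=\partial\Hy$.

\begin{lem}\label{grid}
There are vectors $a_{i,m}\in\Bbbk^{d+2}$, $1\le i\le d$, $0\le m\le N$, with
$q(a_{i,m})=1$, such that the functions $\ell_{i,m}:=\ell_{a_{i,m}}$ have the
following properties.
\begin{enumerate}
\item If $m<m'$, then $\langle a_{i,m},a_{i,m'}\rangle>1$. Moreover,
$\ell_{i,m'}(v)\ge0$ implies $\ell_{i,m}(v)>0$ for every non-zero vector $v$ in
the closed future cone.
\item $|\ell_{i,m}(v(y))-(y_i-m)|<\frac12$ for all $y\in\phi(U)$.
\end{enumerate}
\end{lem}
\begin{proof}
For $z\in\R^d$ and $r>0$ the unit vector $a_r:=(r^2v_\infty-v(z))/r$ satisfies
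$$\ell_{a_r}(v(y))=\frac{\|y-z\|_2^2-r^2}{2r}\ ,\qquad
\langle a_r,a_{r'}\rangle=\frac{r^2+r'^2}{2rr'}\ .$$
Take $z=-Le_i$ and $r=L+m$. For fixed $i$ the corresponding spheres are
concentric, which gives 1. For large $L$ we also get 2. Both conditions are
open. The quadric $\{q=1\}$ has a $\Bbbk$-rational point, so its
$\Bbbk$-rational points are dense.
\end{proof}

\subsubsection{}
Let $o:=(1,0,\dots,0)$ and $\cA:=\{o\}\cup\{a_{i,m}\}$. This finite set is now
fixed. The next construction depends on a large number $R$, which will be chosen
in \ref{choice}.

\begin{lem}\label{congr}
For every $R>0$ there is a torsion-free cocompact lattice
$\Gamma\subset SO^+(q)$ with the following property. Let $a,b\in\cA$,
$a'\in\Gamma a$ and $b'\in\Gamma b$. Assume that $|\ell_{a'}(x)|\le R$ and
$|\ell_{b'}(x)|\le R$ for some $x\in\Hy$. Then
$\langle a',b'\rangle=\langle a,b\rangle$. If in addition $a=b$, then $a'=b'$.
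\end{lem}
\begin{proof}
The Galois conjugate of $q$ is positive definite. Hence $q$ is anisotropic over
$\Bbbk$, and $SO^+(q,\Z[\sqrt2])$ is a cocompact lattice \cite{BHC}. Let
$\Gamma$ be its principal congruence subgroup of level $p$ for a rational prime
$p\ge3$. It is torsion-free. If the integer $D$ clears the denominators of
$\cA$, then
$$\Delta:=\langle a',b'\rangle-\langle a,b\rangle\in pD^{-2}\Z[\sqrt2]\ .$$
The component of $a'$ orthogonal to $x$ has squared length at most $q(a)+R^2$,
and similarly for $b'$. So $|\Delta|$ is bounded in terms of $\cA$ and $R$. The
Cauchy--Schwarz inequality for the conjugate form bounds the conjugate of
$\Delta$ in terms of $\cA$. For large $p$ this forces $\Delta=0$. If $a=b$, then
it follows that $q(a'-b')=0$, and hence $a'=b'$.
\end{proof}

\subsubsection{}\label{walls}
A wall of type $(i,m)$ is a hyperplane $\{\ell_{a'}=0\}$ with
$a'\in\Gamma a_{i,m}$. Fix $i$. By Lemmas \ref{grid} and \ref{congr}, the walls
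of the types $(i,0),\dots,(i,N)$ form a locally finite family of pairwise
disjoint hyperplanes, and each of them has only one of these types. The
components of their complement, called chambers, are the vertices of a tree
whose edges are the walls.

We consider functions from the set of chambers to $\{0,\dots,N+1\}$ which obey
the following rule: on crossing a wall of type $(i,m)$, the transposition
$(m,m+1)$ is applied to the value. The value on one chamber can be chosen freely
and determines the function. Thus there are $N+2$ such functions, and $\Gamma$
permutes them. Let $\Gamma'\subset\Gamma$ be a subgroup of finite index which
fixes all these functions for all $i$. Then $Y:=\Gamma'\backslash\Hy$ is a
closed hyperbolic manifold.

The set
$$B:=\{x\in\Hy\mid |\ell_a(x)|<R\ \text{for all}\ a\in\cA\}$$
is convex. We assume that $R$ is so large that $B$ meets all hyperplanes
$\{\ell_{i,m}=0\}$. By Lemma \ref{congr} it meets no other wall. On $B$ the
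function $x\mapsto\#\{m\mid\ell_{i,m}(x)>0\}$ obeys the rule by Lemma
\ref{grid}. Let $t_i$ be its extension to all chambers.

\subsubsection{}
Let $P_{i,m}\subset\Hy$ be the closure of $\{t_i>m\}$. Its boundary is a union
of walls of type $(i,m)$, one of which is $\{\ell_{i,m}=0\}$. Let $w_{i,m}$ be
the hyperbolic sine of the signed distance to $\partial P_{i,m}$, taken positive
inside $P_{i,m}$. We also put $w_0:=\min_{o'\in\Gamma o}|\ell_{o'}|$. These
continuous functions descend to $Y$.

\begin{lem}\label{wprop}
\begin{enumerate}
\item We have $w_0>0$ and $w_{i,0}>w_{i,1}>\dots>w_{i,N}$.
\item Let $x\in\Hy$. Those functions $w_j$ among $w_0$ and the $w_{i,m}$ which
satisfy $|w_j(x)|<R$ agree near $x$ with linear functions $\ell_{b_j}$. The
numbers $|\langle b_j,b_k\rangle|$ are at most
$\max_{a,b\in\cA}|\langle a,b\rangle|$.
\item On $B$ we have $w_{i,m}=\ell_{i,m}$ and $w_0=-\ell_o$.
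\end{enumerate}
\end{lem}
\begin{proof}
The first assertion holds because $P_{i,m+1}\subset\inte P_{i,m}$. Assume that
$|w_j(x)|<R$. By Lemma \ref{congr}, near $x$ exactly one vector $a'$ of the
relevant $\Gamma$-orbit satisfies $|\ell_{a'}|<R$. Hence $w_j=\pm\ell_{a'}$ near
$x$, and the same lemma gives the bound on the scalar products. On $B$ the
vector $a'$ is the element of $\cA$ itself.
\end{proof}

\subsubsection{}
We define a continuous map $f\colon Y\to[0,N]^d$ by
$$f_i:=m+\frac{w_{i,m}}{w_{i,m}-w_{i,m+1}}\qquad\text{where}\quad
w_{i,m}\ge0\ge w_{i,m+1}\ .$$
We put $f_i:=0$ where $w_{i,0}\le0$ and $f_i:=N$ where $w_{i,N}\ge0$. For
$0<m<N$ the functions $f_i-m$ and $w_{i,m}$ have the same sign and the same
zeros. We form the fibre product
$$X:=\{(x,u)\in Y\times U'\mid f(x)=\phi(u),\ \dist(u,U)<7\}\ .$$
Since $\phi$ is a local homeomorphism, so is the projection $X\to Y$. This makes
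$X$ a hyperbolic manifold. Its subset $X_0:=X\cap(Y\times U_0)$ is compact.

\subsection{A closed convex hypersurface}

\subsubsection{}\label{smoothmax}
We need homogeneous smoothings of the maximum and the minimum. Choose a smooth
function $\chi$ on $\R$ with $\chi=0$ on $(-\infty,\frac12]$, $\chi'>0$ on
$(\frac12,\infty)$, and $\chi(1)=1$. For a finite tuple $s$ with $\max s_j>0$
define $\mu(s)>0$ by
$$\sum_j\chi(s_j/\mu(s))=1\ .$$
For a tuple of positive numbers put $\nu(s):=1/\mu((1/s_j)_j)$. Both functions
are smooth and positively homogeneous of degree one. They are the identity in
the case of one variable, and they satisfy
$$\max s_j\le\mu(s)<2\max s_j\ ,\qquad \tfrac12\min s_j<\nu(s)\le\min s_j\ .$$
An argument with $s_j<\mu(s)/2$ can be omitted without changing $\mu$ near $s$.
An argument with $s_j>2\nu(s)$ can be omitted without changing $\nu$ near $s$.
We extend $\nu$ continuously by zero to non-negative tuples with a vanishing
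entry.

\subsubsection{}
For $0\le m<N$ we define the positive function
$$T_{i,m}:=\tfrac14(w_{i,m}^2+w_{i,m+1}^2)^{1/2}$$
on $Y$. For $Q\in\cQ$ with $\phi(Q)=\prod_i[m_i,m_i+1]$ we put
$$D_Q:=\mu\big((-w_{i,m_i},\,w_{i,m_i+1})_{i=1,\dots,d}\big)$$
outside $f^{-1}(\phi(Q))$, and $D_Q:=0$ on $f^{-1}(\phi(Q))$. This is a
continuous function on $Y$. By Lemma \ref{grid} and compactness there is an
$\epsilon>0$, depending only on $\cA$, such that on $\Hy$
\begin{equation}\label{eps}
2\epsilon|\ell_o|<\tfrac14(\ell_{i,m}^2+\ell_{i,m+1}^2)^{1/2}
\quad\text{for all}\ i,m\ .
\end{equation}
We now define $F\colon X\to[0,\infty)$ by
$$F(x,u):=\nu\Big(\epsilon w_0(x),\ (T_{i,m}(x))_{i,m},\
(D_Q(x))_{Q\in\cQ,\ \dist(u,Q)<2}\Big)\ .$$

\begin{lem}\label{Fcont}
Locally on $X$, the function $F$ is given by this formula with a fixed list of
cubes. It is continuous, and it vanishes if $u$ is a frontier point of $U_0$.
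\end{lem}
\begin{proof}
Assume that $1\le\dist(u,Q)\le3$. By \ref{cubes}, the point $f(x)=\phi(u)$ has
distance at least $1$ from $\phi(Q)$. So $f_i(x)\ge m_i+2$ or $f_i(x)\le m_i-1$
for some $i$. In the first case $w_{i,m_i+1}>w_{i,m_i+2}\ge0$ at $x$, and
therefore
$$D_Q\ge w_{i,m_i+1}>2T_{i,m_i+1}\ .$$
In the second case we get $D_Q>2T_{i,m_i-1}$ in the same way. By
\ref{smoothmax} it does not matter near $(x,u)$ whether $Q$ is on the list. This
proves the first assertion and the continuity. A frontier point of $U_0$ lies in
some $Q\in\cQ$, and then $D_Q(x)=0$.
\end{proof}

\subsubsection{}
For $c>0$ we put
$$Z:=\{F=c\}\cap X_0\ .$$
By Lemma \ref{Fcont}, the set $Z$ is compact and open in $\{F=c\}$.

\begin{lem}\label{convex}
There is a constant $C_0$, independent of $c$, $R$ and $\Gamma$, with the
following property. If $c>C_0$ and $R>C_0c$, then $F$ is smooth near $Z$, and on
$Z$ we have $dF\ne0$ and $\Hess F>0$.
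\end{lem}
\begin{proof}
In this proof $C$ denotes constants which are independent of $c$, $R$ and
$\Gamma$. We work near a point of $Z$, with a local lift $x\in\Hy$. We omit the
arguments of $\nu$ which are larger than $2c$ at $x$. The others lie in
$[c,2c]$. In each remaining $D_Q$ we omit the arguments which are smaller than
$D_Q/2$. The others lie in $[c/2,2c]$. All functions $w_j$ which still occur
satisfy $|w_j(x)|\le\max(8,2/\epsilon)\,c$. If $R$ exceeds this number, then
Lemma \ref{wprop} gives
$$F=\Phi(\ell_{b_1},\dots,\ell_{b_l})$$
near $x$, with $l\le C$ and $|\langle b_j,b_k\rangle|\le C$.

The function $\Phi$ is a composition of $\nu$, $\mu$, Euclidean norms and fixed
linear maps. It is smooth and homogeneous of degree one. There are finitely many
possibilities for it, and each constituent is evaluated at $c$ times a point of
a fixed compact subset of its domain of smoothness. Hence, at our point, the
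partial derivatives satisfy $|\Phi_j|\le C$ and $|\Phi_{jk}|\le C/c$. Euler's
relations are $\sum_j\Phi_j\ell_{b_j}=F$ and $\sum_k\Phi_{jk}\ell_{b_k}=0$.

At $x$ we have $dF=d\ell_a$ for $a:=\sum_j\Phi_jb_j$, and $\ell_a(x)=c$. By
\eqref{linear},
$$|\nabla F|^2=q(a)+c^2\ge c^2-C\ .$$
For $\xi\in T_x\Hy$, formula \eqref{linear} also gives
$$\Hess F(\xi,\xi)=c|\xi|^2+
\sum_{j,k}\Phi_{jk}\langle b_j,\xi\rangle\langle b_k,\xi\rangle\ .$$
Number the vectors so that $|\ell_{b_1}(x)|$ is maximal. By the second Euler
relation, the sum does not change if we replace each $b_j$ by
$$b_j':=b_j-\frac{\ell_{b_j}(x)}{\ell_{b_1}(x)}\,b_1\ .$$
These vectors lie in the Euclidean space $T_x\Hy$ and satisfy $q(b_j')\le C$.
Therefore $\Hess F(\xi,\xi)\ge(c-C/c)|\xi|^2$.
\end{proof}

\subsubsection{}
Under the assumptions of Lemma \ref{convex}, the set $Z$ is a closed
hypersurface with unit normal $\mathbf n:=\nabla F/|\nabla F|$. In a local lift
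to $\Hy$ we define the Gauss map $\gamma(x):=\R(x+\mathbf n)\in S^d$. The
derivative of $x+\mathbf n$ in the direction $\xi\in T_xZ$ is
$\xi+\nabla_\xi\mathbf n\in T_xZ$. It is non-zero for $\xi\ne0$, because
$$\langle\nabla_\xi\mathbf n,\xi\rangle=\Hess F(\xi,\xi)/|\nabla F|>0\ .$$
The space $T_xZ$ does not contain $x+\mathbf n$, so $\gamma$ is a local
diffeomorphism. Two local lifts differ by an element of $\Gamma'$. Thus the
Gauss maps define an orientation and a M\"obius structure on $Z$.

\subsubsection{}\label{choice}
It remains to choose $c$ and $R$ and to embed $U$ into $Z$. For large $c$ the
set $S_c:=\{-\epsilon\ell_o=c\}\subset\Hy$ is a metric sphere. For $y\in\R^d$
let $x_c(y)\in S_c$ be the point on the ray from the centre to $y$. As
$c\to\infty$, the vector $x_c(y)/c$ converges to a positive multiple of $v(y)$,
uniformly on $\phi(U)$. By Lemma \ref{grid} we can fix $c>C_0$ such that
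$\ell_{i,m}(x_c(y))$ has the sign of $y_i-m$ whenever $y\in\phi(U)$ and
$|y_i-m|\ge1$. Then we fix $R>C_0c$ such that $S_c\subset B$ and such that the
assumption of \ref{walls} holds.

By Lemma \ref{wprop}, the point $f(x_c(y))$ has distance at most $2$ from $y$
for $y\in\phi(U)$. For $u\in U$ let $\psi(u)$ be the point at distance at most
$2$ from $u$ with $\phi(\psi(u))=f(x_c(\phi(u)))$. We get a continuous map
$$j\colon U\to X_0\ ,\qquad j(u):=(\Gamma'x_c(\phi(u)),\psi(u))\ .$$
The distance from $\psi(u)$ to every cube of $\cQ$ is larger than $3$, so no
$D_Q$ enters the definition of $F$ near $j(u)$. By \eqref{eps} the arguments
$T_{i,m}$ can be omitted, too. Hence $F=-\epsilon\ell_o$ near $j(u)$. It follows
that $j(u)\in Z$, that $\mathbf n$ is the outer radial vector there, and that
$\gamma\circ j=\phi$.

Finally assume that $j(u)=j(u')$. Then $x_c(\phi(u'))=hx_c(\phi(u))$ for some
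$h\in\Gamma'$. At this point both $|\ell_o|$ and $|\ell_{ho}|$ are smaller than
$R$, so $ho=o$ by Lemma \ref{congr}. Since $\Gamma$ is discrete and
torsion-free, $h=1$. Thus $\phi(u)=\phi(u')$. We also have $\dist(u,u')\le4$,
and therefore $u=u'$. So $j$ is an embedding of M\"obius manifolds, and
Proposition \ref{embed} is proved. \qed

\section{From formal fillings to M\"obius fillings}\label{filling}

\subsection{The filling theorem}

\subsubsection{}
A formal M\"obius structure on a compact manifold is in general not homotopic to
a holonomic one. The next theorem shows that this can be repaired by changing
the interior of the manifold.

\begin{theorem}\label{fill}
Let $W$ be a compact manifold of dimension $m\ge3$ with a formal M\"obius
structure which is holonomic near $\partial W$.
\begin{enumerate}
\item There is a compact M\"obius manifold $W'$ with $\partial W'=\partial W$
which agrees with $W$ near the boundary.
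\item If $W$ is closed, then there are closed M\"obius manifolds $W'$ and $Z$
with $[W]=[W']-[Z]$ in $\Omega_m(G_m)$.
\end{enumerate}
\end{theorem}

\subsubsection{}
We will use the $h$-principle for transverse maps in the following form.

\begin{theorem}[Gromov \cite{Gro}, Phillips \cite{Phi}]\label{GP}
Let $\cF$ be a foliation with normal bundle $N\cF$. Let $W_0$ be a compact
$m$-manifold which is obtained from a compact, possibly empty, $m$-manifold
$W_1$ by attaching handles of index less than $m$. Consider a fibrewise
surjective bundle map $TW_0\to N\cF$ which near $W_1$ is induced by the
differential of its base map. It is homotopic through such maps, relative to
$W_1$, to the bundle map induced by a map transverse to $\cF$. The same holds
for paths of bundle maps, relative to end points which are already induced by
transverse maps.
\end{theorem}

\subsection{Construction of the filling}

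\subsubsection{}
We can assume that $W$ is connected. Choose concentric closed balls
$D'\subset\inte D$ in the interior of $W$, and put $W_0:=W\setminus\inte D$.
This manifold is obtained from a collar of $\partial W$ by attaching handles of
index less than $m$.

We apply Theorem \ref{GP} to $(s,\alpha)$ and the foliation of $S(E)$ defined by
the flat connection. We extend the resulting homotopy $(s_t,\alpha_t)$ to $W$.
The maps $s_t$ need not be sections, but their projections to $W$ form a
homotopy which starts at the identity. Parallel transport along this homotopy
turns them into sections. Since the connection is flat, this preserves the
covariant derivatives. We can therefore assume that the structure is holonomic
near $W_0$. Over a ball all formal structures are homotopic, so we can also
assume that it is holonomic near $D'$.

\subsubsection{}
Write $D\setminus\inte D'=\Sigma\times[0,1]$, where $\Sigma=S^{m-1}$ and
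$\Sigma\times\{0\}=\partial D$. Fix a flat trivialization of $E$ near $D$ and a
small $\delta>0$. The restrictions of the structure to
$\Sigma\times[t-2\delta,t+2\delta]$, $t\in[0,1]$, form a path of fibrewise
isomorphisms $T(\Sigma\times[-2\delta,2\delta])\to TS^m$ with holonomic end
points. We apply Theorem \ref{GP} to the foliation of $S^m$ by points. It
deforms this path, relative to its end points, into a smooth path of immersions
$$g_t\colon\Sigma\times[-2\delta,2\delta]\to S^m\ .$$
After decreasing $\delta$, the image of each $g_t$ has small volume and so
misses a point.

Let $J(t,r)$ be the $1$-jet of $g_t$ along $\Sigma\times\{r\}$. Through $J$,
every path in the rectangle $[0,1]\times[0,\delta]$ defines a formal M\"obius
structure on a cylinder over $\Sigma$. Up to homotopy relative to the boundary,
the structure on $D\setminus\inte D'$ is the one defined by the edge $r=0$.

\subsubsection{}
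Choose a smooth function $\lambda\colon[0,\delta]\to[0,1]$ which is $0$ near $0$
and $1$ near $\delta$. Let $K$ be a large integer and $t_j:=j/K$. For
$j=1,\dots,K$ the map
$$\Sigma\times[0,\delta]\to S^m\ ,\qquad
(z,r)\mapsto g_{t_{j-1}+\lambda(r)/K}(z,r)$$
is $C^1$-close to $g_{t_j}$, and hence is an immersion. Let $A_j$ be the
cylinder with the resulting M\"obius structure. It agrees with $g_{t_{j-1}}$
near $r=0$ and with $g_{t_j}$ near $r=\delta$.

By Proposition \ref{embed}, the cylinder $\Sigma\times[-2\delta,2\delta]$ with
the structure $g_{t_j}$ embeds into a closed M\"obius manifold $Z_j$. Let
$U_j\subset Z_j$ be the image of $\Sigma\times[0,\delta]$, and put
$Z_j^\circ:=Z_j\setminus\inte U_j$. The two boundary components of $Z_j^\circ$
have the collars $\Sigma\times[\delta,2\delta)$ and $\Sigma\times(-\delta,0]$,
both with the structure $g_{t_j}$. The first collar continues $A_j$. The second
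is continued by $A_{j+1}$, or by $D'$ if $j=K$. Therefore
$$W':=W_0\cup A_1\cup Z_1^\circ\cup A_2\cup Z_2^\circ\cup\dots\cup A_K\cup
Z_K^\circ\cup D'$$
is a compact M\"obius manifold. This proves the first assertion of Theorem
\ref{fill}.

\subsection{The bordism class}

\subsubsection{}
Now let $W$ be closed. We deform the edge $r=0$ of the rectangle into a zigzag.
It consists of the arcs $r\mapsto(t_{j-1}+\lambda(r)/K,r)$ and the segments from
$(t_j,\delta)$ down to $(t_j,0)$. For large $K$, linear interpolation of the
differentials connects the formal structure of the $j$-th arc with that of
$A_j$, relative to the ends. Let $U_j'$ be the cylinder with the formal
structure of the $j$-th segment. Up to homotopy of formal structures we get
$$W=W_0\cup A_1\cup U_1'\cup\dots\cup A_K\cup U_K'\cup D'\ .$$
Thus $W'$ is obtained from $W$ by replacing each $U_j'$ by $Z_j^\circ$.

\subsubsection{}
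In any bordism theory we have
$$[P\cup Q]+[P'\cup Q']=[P\cup Q']+[P'\cup Q]$$
when all four unions are taken along the same structured boundary. Indeed,
$[P\cup Q]-[P'\cup Q]$ is the difference class of the null-bordisms $P$ and
$P'$, and it does not depend on $Q$.

We apply this with $Q=U_j'$, $P'=U_j$ and $Q'=Z_j^\circ$. It shows that the
$j$-th replacement changes the bordism class by $[Z_j]-[U_j\cup U_j']$. The
structure on $U_j\cup U_j'=\Sigma\times S^1$ is defined by a loop in the
rectangle. It is therefore homotopic to the product structure defined by the
constant loop at $(1,0)$. The jet $J(1,0)$ extends to a structure on $D'$, so
this product bounds $D'\times S^1$. We conclude that
$[W']=[W]+\sum_j[Z_j]$. This proves the second assertion of Theorem \ref{fill}
with $Z=\bigsqcup_jZ_j$. \qed

\section{The conformal cobordism group}\label{group}

\subsection{A complete invariant}

\subsubsection{}\label{kappa}
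We first discuss the reversal of orientation. Let $\tilde G_m:=O^+(m+1,1)$,
which contains $G_m$ with index two. The universal flat bundle on $BG_m$ is
pulled back from $B\tilde G_m$. Hence the deck transformation $\theta$ of the
double covering $BG_m\to B\tilde G_m$ induces an involution $\iota$ of $MG_m$.
On a triple $(M,E,\tau)$ it reverses the orientations of $M$ and $E$. For a
closed M\"obius manifold we thus have $[-M]=\iota[M]$.

We put $\kappa:=-\iota$. Since $\iota$ reverses the Thom class, $\kappa$
corresponds to $\theta_*$ under the Thom isomorphism.

Let $\mathrm{st}\colon\Omega_*(G_m)\to\Omega_*(G_{m+1})$ be the stabilization
$E\mapsto E\oplus\R$. The reflection in the new summand is a flat isomorphism
between the two orientations of $E\oplus\R$. It changes $\tau$ by a reflection
in a trivial summand, and this gives the inverse bordism class. Therefore
\begin{equation}\label{stk}
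\kappa\circ\mathrm{st}=\mathrm{st}\circ\kappa=\mathrm{st}\ ,\qquad
\mathrm{st}[-M]=-\mathrm{st}[M]\ .
\end{equation}

\subsubsection{}\label{thick}
Let $M$ be a closed M\"obius $n$-manifold with flat bundle $E_M$. Choose a
future null section $\sigma$ which spans the line $s$, and a null section $\rho$
with $\langle\sigma,\rho\rangle=-\frac12$. Let $v$ be the unit section of the
second summand of $E_M\oplus\R$. The null vectors $\sigma+rv+r^2\rho$ define a
M\"obius structure on $M\times(-\delta,\delta)$ for small $\delta$. Its charts
map $M\times\{0\}$ into the round sphere orthogonal to $v$. So $M$ is an umbilic
hypersurface, and the induced conformal structure is the given one. We call this
the thickening of $M$.

\begin{prop}\label{complete}
Let $n\ge3$. Two closed conformally flat $n$-manifolds $M_0,M_1$ are conformally
cobordant if and only if $\mathrm{st}[M_0]=\mathrm{st}[M_1]$. Hence conformal
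cobordism is an equivalence relation, and $M\mapsto\mathrm{st}[M]$ induces an
isomorphism
$$\CF_n\cong\operatorname{im}\big(\mathrm{st}\colon\Omega_n(G_n)\to
\Omega_n(G_{n+1})\big)\ .$$
\end{prop}
\begin{proof}
By \eqref{stk}, the first assertion says that $M$ bounds conformally if and only
if $\mathrm{st}[M]=0$.

Let $M$ be the umbilic boundary of a compact M\"obius manifold $W$. Umbilic
hypersurfaces of $S^{n+1}$ are locally round spheres. The unit vectors which
define these cooriented spheres form a parallel section of $E_W$ along $M$. This
section identifies $(E_W)_{|M}$ with $E_M\oplus\R$, compatibly with
$TW_{|M}=TM\oplus\R$. Thus $W$ is a null-bordism of $\mathrm{st}[M]$.

Conversely, let $(W,E,\tau)$ be a null-bordism of $\mathrm{st}[M]$. Near the
boundary we can assume that $\tau$ is the stabilization of the isomorphism
$\R\oplus TW\cong E^+$ given by the thickening of $M$. The space $O/O(n+2)$ is
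$(n+1)$-connected, and $\dim W=n+1$. Hence $\tau$ is homotopic, relative to a
collar, to the stabilization of an isomorphism $\R\oplus TW\cong E^+$ on all of
$W$. By \ref{unstable} we obtain a formal M\"obius structure on $W$ which is the
thickening near the boundary. Theorem \ref{fill} now shows that $M$ bounds
conformally.

The classes $\mathrm{st}[M]$ of closed M\"obius manifolds form a subgroup by
\eqref{stk}. It remains to see that this subgroup is the whole image of
$\mathrm{st}$. Since $O/O(n+1)$ is $n$-connected, every element of
$\Omega_n(G_n)$ is the class of a closed $n$-manifold with a formal M\"obius
structure. By the second part of Theorem \ref{fill} it is a difference of
classes of M\"obius manifolds.
\end{proof}

\subsection{Stabilization}

\subsubsection{}
In order to identify the image in Proposition \ref{complete} we use two results
on the integral homology of discrete groups. Both are also discussed in
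\cite[Chapter 9]{Dup}.

\begin{theorem}\label{stab}
\begin{enumerate}
\item (Sah \cite{Sah}) The map $H_p(O(l)^\delta)\to H_p(O(l+1)^\delta)$ is
bijective for $p<l$ and surjective for $p=l$.
\item (B\"okstedt, Brun and Dupont \cite{BBD}) The map
$H_p(O(l)^\delta)\to H_p(O^+(l,1)^\delta)$ is bijective for $p<l$.
\end{enumerate}
\end{theorem}

It follows that $O^\delta\to\tilde G_\infty$ is a homology isomorphism. Taking
$l=m+1$ we also get
\begin{equation}\label{relvan}
H_p(\tilde G_\infty,\tilde G_m)=0\qquad\text{for}\ p\le m+1\ .
\end{equation}
These statements concern the groups which contain reflections. The next lemma
extracts what we need for the orientation-preserving subgroups. Let $\cC_m$ be
the cofibre of $MG_m\to MG_\infty$. It inherits the involution $\kappa$.

\begin{lem}\label{nofix}
The group $\pi_m(\cC_m)$ has no non-zero $\kappa$-invariant element.
\end{lem}
\begin{proof}
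By \eqref{relvan} and the transfer sequence of a double covering we have
$H_p(G_\infty,G_m;\F_2)=0$ for $p\le m+1$. By the Thom and Hurewicz theorems,
the mod $2$ homotopy groups of $\cC_m$ vanish in the same range. Hence
$\pi_m(\cC_m)$ has no $2$-torsion.

The idempotent $(1+\kappa)/2$ splits off a summand of $\cC_m[\frac12]$. The
homology of this summand is the $\theta$-invariant part of
$H_*(G_\infty,G_m;\Z[\frac12])$, which is
$H_*(\tilde G_\infty,\tilde G_m;\Z[\frac12])$. By \eqref{relvan} the summand is
$(m+1)$-connected. So a $\kappa$-invariant element of $\pi_m(\cC_m)$ is
annihilated by a power of $2$, and therefore vanishes.
\end{proof}

\subsubsection{}
\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{stk}, the involution $\kappa$ acts trivially on $\Omega_*(G_\infty)$.
Lemma \ref{nofix} therefore shows that $\Omega_m(G_\infty)\to\pi_m(\cC_m)$ is
zero for all $m$. For $m=n$ we see that $\Omega_n(G_n)\to\Omega_n(G_\infty)$ is
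surjective. For $m=n+1$ we get a $\kappa$-equivariant isomorphism
$$\pi_{n+1}(\cC_{n+1})\cong\ker\big(\Omega_n(G_{n+1})\to\Omega_n(G_\infty)\big)\ .$$
The image of $\mathrm{st}$ is $\kappa$-invariant elementwise, so it meets this
kernel trivially. Proposition \ref{complete} now gives
$\CF_n\cong\Omega_n(G_\infty)$.

It remains to compare $G_\infty$ with $SO^\delta$. We know that
$O^\delta\to\tilde G_\infty$ is a homology isomorphism. The transfer sequences
show that $SO^\delta\to G_\infty$ is an isomorphism on $\F_2$-homology.
Conjugation by a reflection acts trivially on the homology of $SO^\delta$ and of
$G_\infty$, since on each finite stage it agrees with an inner automorphism of
the next one. Hence $SO^\delta\to G_\infty$ is an isomorphism on
$\Z[\frac12]$-homology, too. It is thus an integral homology isomorphism, and
$MSO^\delta\to MG_\infty$ is an equivalence. None of these maps changes the
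underlying oriented bordism class.
\end{proof}

\section{Calculations}\label{calc}

\subsection{The $\eta$-invariant}

\subsubsection{}\label{einv}
Let $(M,E,\tau)$ represent a class in $\Omega_{4k-1}(G_\infty)$, and assume that
$M$ bounds a compact oriented manifold $W$. Choose a connection $\nabla$ on the
stable tangent bundle of $W$ which on a collar corresponds, under $\tau$, to the
flat connection of $E$. We put
$$e(M,E,\tau):=\int_WL_k(\nabla)\in\R/\Z\ .$$
Here the Hirzebruch form $L_k(\nabla)$ is written as a polynomial in the traces
of the even powers of the curvature. By the signature theorem, $e$ does not
depend on the choices. Since $L_k$ vanishes for flat connections, $e$ is a
homomorphism on the kernel of $\Omega_{4k-1}(G_\infty)\to\Omega^{SO}_{4k-1}$.

\begin{lem}\label{eta}
If $M$ is a closed conformally flat $(4k-1)$-manifold which is an oriented
boundary, then $e[M]=\eta(M)$ in $\R/\Z$.
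\end{lem}
\begin{proof}
Let $\sigma$ be as in \ref{thick}, and let $\nabla^1$ be the flat connection of
$E_M$. The map $\nabla^1\sigma$ embeds $TM$ into $E_M$ and induces a metric in
the conformal class. We choose $\rho$ orthogonal to the image. This gives an
orthogonal splitting $E_M=(\R\sigma\oplus\R\rho)\oplus TM$, which represents
$\tau$.

Write $\nabla^1=\nabla^0+A$, where $\nabla^0$ is block diagonal and $A$ is
off-diagonal. The sections $\sigma$ and $\rho$ are $\nabla^0$-parallel. On $TM$
the connection $\nabla^0$ is metric and torsion-free, so it is the Levi-Civita
connection. By \cite{APS}, the number $\eta(M)$ modulo $\Z$ is the integral of
\ref{einv} with the boundary value $\nabla^0$ in place of $\nabla^1$.

The difference of the two integrals is the integral of $L_k$ for the connection
$\nabla^0+tA$ on $M\times[0,1]$. The off-diagonal part of the curvature of
$\nabla^1$ is $d^{\nabla^0}A$, and so it vanishes. Hence the curvature on
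$M\times[0,1]$ is the sum of $dt\wedge A$ and a block diagonal form without
$dt$. The traces of its powers do not contain $dt$. Therefore the form $L_k$
vanishes on $M\times[0,1]$.
\end{proof}

\subsection{Dimension three}

\subsubsection{}
We need the following results of Dupont, Parry, Sah and Suslin. We refer to
\cite{DPS}, \cite{BBD} and the account in \cite[Chapters 7--10]{Dup}. Let
$\hat c_2\colon H_3(SU(2)^\delta)\to\R/\Z$ be the Cheeger--Chern--Simons class,
and let $\mathcal P(S^3)$ be the scissors congruence group.

\begin{theorem}\label{su2}
\begin{enumerate}
\item We have $H_1(SU(2)^\delta)=0$ and $H_2(SU(2)^\delta)\cong K_2(\C)^+$. The
latter is a $\Q$-vector space of uncountable dimension.
\item The standard representation induces an isomorphism
$H_3(SU(2)^\delta)\cong\Kind(\C)^+$. This group is divisible, and $\hat c_2$
maps its torsion subgroup isomorphically onto $\Q/\Z$.
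\item The group $H_3(SU(2)^\delta)$ is isomorphic to the kernel of the Dehn
invariant on $\mathcal P(S^3)/\Z[S^3]$. Under this isomorphism $\hat c_2$
corresponds, up to sign, to the volume divided by $2\pi^2$.
\end{enumerate}
\end{theorem}

\subsubsection{}\label{tensor}
We will use the following observation twice. Let $V_1,V_2$ be two
representations of a group in $SL(2,\C)$. On rational $H_3$, the map to
$\Kind(\C)\otimes\Q$ induced by $V_1\otimes V_2$ is twice the sum of the maps
induced by $V_1$ and $V_2$. Indeed, $SL(2,\C)$ is perfect, so the rational $H_3$
of $SL(2,\C)\times SL(2,\C)$ is the sum of the groups of the two factors. On
each factor the tensor product restricts to two copies of the standard
representation.

\subsubsection{}
For $G=SU(2)$, $SO(3)$ or $SO$ we put $h_k(G):=H_k(BG,BG^\delta;\Z)$. The
Chern--Weil forms of a flat bundle vanish. Hence $c_2$ and $p_1$ define
real-valued homomorphisms on the respective groups $h_4(G)$, and there are exact
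sequences
\begin{equation}\label{hseq}
0\to H_4(BG;\Q)\to h_4(G)\otimes\Q\to H_3(G^\delta;\Q)\to0\ .
\end{equation}

\begin{lem}\label{hlem}
We have $h_k(SO)=0$ for $k\le2$, and $h_3(SO)$ and $h_4(SO)$ are $\Q$-vector
spaces. The adjoint representation induces isomorphisms
$h_k(SU(2))\cong h_k(SO)$ for $k\le4$. Complexification induces an isomorphism
$H_3(SO^\delta;\Q)\cong\Kind(\C)^+\otimes\Q$.
\end{lem}
\begin{proof}
We start with $SU(2)$. By Theorem \ref{su2} we have $h_k(SU(2))=0$ for $k\le2$,
and $h_3(SU(2))$ is a $\Q$-vector space. There is an exact sequence
$$0\to\Z\to h_4(SU(2))\to H_3(SU(2)^\delta)\to0\ .$$
The map $c_2\colon h_4(SU(2))\to\R$ is the inclusion on $\Z$ and induces
$\hat c_2$ on the quotient. It therefore maps the preimage of the torsion
subgroup of $H_3(SU(2)^\delta)$ isomorphically onto $\Q$. The quotient by this
preimage is divisible and torsion-free. So $h_4(SU(2))$ is a $\Q$-vector space.

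The homotopy fibre $\mathfrak F$ of $BG^\delta\to BG$ is the same for $SU(2)$
and $SO(3)$. Consider the spectral sequences
$$H_p(BG;\tilde H_{q-1}(\mathfrak F))\Rightarrow h_{p+q}(G)\ .$$
For $SU(2)$ we get $\tilde H_{k-1}(\mathfrak F)=h_k(SU(2))$ for $k\le4$. These
groups are $\Q$-vector spaces, and $\tilde H_p(BSO(3);\Q)=0$ for $p\le3$. Hence
$h_k(SU(2))\cong h_k(SO(3))$ for $k\le4$.

Next we show that $P_k:=H_k(SO^\delta,SO(3)^\delta)$ vanishes for $k\le3$. By
Theorem \ref{stab} we have $H_k(O^\delta,O(3)^\delta)=0$ in this range. The
transfer gives $P_k/2P_k=0$ and $1+\theta_*=0$ on $P_k$, where $\theta$ is again
the deck transformation. It acts trivially on the homology of $SO(3)^\delta$ and
of $SO^\delta$, so $(1-\theta_*)^2=0$ on $P_k$. Thus $4P_k=0$, and therefore
$P_k=0$.

The group $H_k(BSO,BSO(3))$ vanishes for $k\le3$. For $k=4$ it is $\Z/2\Z$ and
is detected by $w_4$. This class is non-zero on the group of diagonal matrices
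in $SO^\delta$. Hence $P_4\to H_4(BSO,BSO(3))$ is surjective. It follows that
the total cofibre of the square formed by $BSO(3)^\delta$, $BSO^\delta$,
$BSO(3)$ and $BSO$ has no reduced homology in degrees $\le4$. So
$h_k(SO(3))\to h_k(SO)$ is bijective for $k\le3$ and surjective for $k=4$.

Finally let $V$ be the standard representation of $SU(2)$. Then $V\otimes V$ is
the sum of the complexified adjoint representation and a trivial one. By
\ref{tensor} and Theorem \ref{su2}, the composition
$$H_3(SU(2)^\delta;\Q)\to H_3(SO^\delta;\Q)\to\Kind(\C)^+\otimes\Q$$
is four times an isomorphism. The adjoint representation satisfies $p_1=-4c_2$,
so it also induces an isomorphism on $H_4(BG;\Q)$. By \eqref{hseq}, the map
$h_4(SU(2))\to h_4(SO)$ is rationally injective. Its domain is torsion-free, so
it is injective, and hence bijective. The last assertion now follows from
\eqref{hseq}.
\end{proof}

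\subsubsection{}
\begin{proof}[Proof of Theorem \ref{three}]
The cofibre of the forgetful map $MSO^\delta\to MSO$ has the homology $h_*(SO)$.
By Lemma \ref{hlem} it is $2$-connected, and its third homotopy group is a
$\Q$-vector space. So the Hurewicz map identifies its fourth homotopy group with
$h_4(SO)$. We have $\Omega_4^{SO}=\Z[\C P^2]$ and $\Omega^{SO}_3=0$. With
Theorem \ref{main} we get
$$\CF_3\cong\Omega_3(SO^\delta)\cong h_4(SO)/\Z\zeta\ ,$$
where $\zeta$ is the image of $[\C P^2]$. By Lemma \ref{eta}, the
$\eta$-invariant modulo $\Z$ is induced by $p_1/3\colon h_4(SO)\to\R$. This map
sends $\zeta$ to $1$. By \eqref{hseq} and Lemma \ref{hlem}, the map $\beta$ is
the projection onto
$$h_4(SO)/\Q\zeta\cong H_3(SO^\delta;\Q)\cong\Kind(\C)^+\otimes\Q\ .$$
Its kernel is $\Q\zeta/\Z\zeta$, and $\eta(r\zeta)=r$ for $r\in\Q$. The
extension splits because $\Q/\Z$ is divisible.
\end{proof}

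\begin{proof}[Proof of Corollary \ref{hilbert}]
The preceding proof identifies the kernel of $\eta\colon\CF_3\to\R/\Z$ with the
kernel of $p_1$ on $h_4(SO)$. By Lemma \ref{hlem} this is the kernel of $c_2$ on
$h_4(SU(2))$, which in turn is isomorphic to the kernel of $\hat c_2$. By
Theorem \ref{su2}, the latter is isomorphic to the group of elements of
$\mathcal P(S^3)$ with vanishing volume and Dehn invariant. Two polytopes are
scissors congruent exactly when their classes in $\mathcal P(S^3)$ agree
\cite{Dup}.
\end{proof}

\subsection{Manifolds of constant curvature}

\subsubsection{}
We now prove Corollary \ref{const}. A spherical space form has a finite
fundamental group, so $\beta(M)=0$. The invariant $\beta$ is multiplied by the
degree under finite coverings, so in the flat case it suffices to consider tori.
Their holonomy lies in the translation group $\R^3\subset G_3$. Conjugation with
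the dilation by $2$ acts on the rational $H_3$ of this discrete group by
multiplication by $8$, and it acts trivially on $H_3(G_3;\Q)$. Hence
$\beta(M)=0$ again. The first assertion now follows from Theorem \ref{three}.

As an example, the lens space $L(p,q)$ bounds conformally if and only if
$q^2\equiv-1\pmod p$. Its $\eta$-invariant is $\pm4s(q,p)$, where $s$ is the
Dedekind sum \cite{APS}. If this is an integer, then the classical congruence
$12p\,s(q,p)\equiv q+q^{-1}\pmod p$ gives $q^2\equiv-1$. Conversely, in this
case $L(p,q)$ has an orientation-reversing isometry, so that $\eta=0$.

\subsubsection{}
The holonomy of a closed hyperbolic $3$-manifold lifts to a representation $V$
in $SL(2,\C)$. We identify $\Kind(\C)\otimes\Q$ with $\cB(\C)\otimes\Q$ in such
a way that the class defined by $V$ is $b(M)$, see \cite{NY2}. The complexified
conformal holonomy is the sum of $V\otimes\bar V$ and a trivial representation.
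By \ref{tensor} we get
$$\beta(M)=2\big(b(M)+\overline{b(M)}\big)\ .$$
With Theorem \ref{three} this proves the second assertion of Corollary
\ref{const} and the injectivity in the third.

\subsubsection{}\label{fields}
Let $M$ be connected, with invariant trace field $k\subset\C$. Then
$b(M)\in\cB(k)\otimes\Q$, and $b(M)\ne0$ because it determines the volume
\cite{NY2}. The rational Bloch groups of number fields inject into
$\cB(\C)\otimes\Q$, satisfy Galois descent, and vanish for totally real fields,
see \cite{NY1}. This has two consequences.

If $k$ is a quadratic extension of a totally real field, then $b+\bar b=0$. In
this case $M$ has finite order in $\CF_3$, and it bounds conformally exactly
when $\eta(M)\in\Z$.

If $k$ has odd degree, then $M$ has infinite order. To see this, let $k'$ be the
complex conjugate field. The field $k\cap k'$ is stable under conjugation and
has odd degree, so it is real. The equation $b=-\bar b$ would give
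$b\in\cB(k\cap k')\otimes\Q$. Then $b=\bar b$, and so $b=0$, which is false.

\subsubsection{}
Choose infinitely many non-real cubic fields $k_j\subset\C$ with distinct Galois
closures. Each is the invariant trace field of a closed arithmetic hyperbolic
$3$-manifold $M_j$ \cite{MR}. The Galois conjugates of $b(M_j)$ span a quotient
of the permutation representation of $\operatorname{Gal}(\bar\Q/\Q)$ on the
three embeddings of $k_j$. This quotient has no invariants, since
$\cB(\Q)\otimes\Q=0$. It is therefore the irreducible two-dimensional
representation associated to $k_j$. These representations have distinct kernels.
So the non-zero vectors $b(M_j)+\overline{b(M_j)}$ lie in distinct isotypic
components and are linearly independent. Thus $\CF_3(H)$ has infinite rank. It
is countable by Mostow rigidity. This completes the proof of Corollary
\ref{const}. \qed

\subsection{Higher dimensions}

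\subsubsection{}
We turn to Corollary \ref{higher}. The block sum of matrices makes
$H_*(SO^\delta;\Q)$ a connected commutative Hopf algebra, and hence a free
graded-commutative algebra. Its product corresponds to the cartesian product in
$\Omega_*(SO^\delta)\otimes\Q$. By Lemma \ref{hlem} and Theorem \ref{su2} it
vanishes in degree one and has uncountable dimension in degree two. By
\ref{fields} it is non-zero in degree three. It is therefore non-zero in all
degrees $\ge2$, and no non-zero element of degree two is a zero divisor.

For $n\ge4$ choose $z\in\Omega_{n-2}(SO^\delta)$ of infinite order. The products
$x\times z$ with $x\in\Omega_2(SO^\delta)$ form a subgroup of uncountable rank.
Let $n=4k-1\ge7$. The surface underlying $x$ bounds a $3$-manifold $W_x$. We can
compute $e(x\times z)$ on the product of $W_x$ with a representative of $z$,
using a sum connection which is flat on the second factor. The form $L_k$ is
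then pulled back from $W_x$ and vanishes. By Lemma \ref{eta}, the conformally
flat manifolds in these classes have integral $\eta$-invariants. This proves the
first assertion.

\subsubsection{}
The Pontrjagin numbers of a manifold with a stably flat tangent bundle vanish.
Conversely, consider a class in $\Omega_n^{SO}$ with vanishing Pontrjagin
numbers. By the theorems of Thom and Wall \cite{Wall} it has order at most two,
and it is represented by a hypersurface $M$ dual to $w_1(P)$ in a closed,
possibly non-orientable, manifold $P$. The class of $M$ depends only on the
unoriented bordism class of $P$.

The unoriented bordism ring is generated by real projective spaces and Milnor
hypersurfaces. We can therefore assume that $TP$ is stably an integral linear
combination of real line bundles. The same then holds for $TM$. A real line
bundle on a compact manifold has finite order in reduced real $K$-theory, so we
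can take the coefficients to be positive. Hence $TM$ is stably isomorphic to a
flat oriented orthogonal bundle. Theorem \ref{main} provides a conformally flat
manifold in the oriented bordism class of $M$. This completes the proof of
Corollary \ref{higher}. \qed

\section{Conclusion}

We have shown that the holonomy of a conformally flat manifold, together with
its identification with the stable tangent bundle, contains all obstructions to
conformal cobordism. This turns the classification into a question about the
homology of the orthogonal group made discrete. In dimension three the
$\eta$-invariant and one class in algebraic $K$-theory form a complete set of
invariants.

Two questions remain open. First, the groups $H_n(SO^\delta;\Q)$ are not known
explicitly for general $n$, so Theorem \ref{main} is less explicit in high
dimensions than in dimension three. Second, we have decided when two hyperbolic
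manifolds are conformally cobordant, but we have not determined which elements
of $\CF_n$ have a hyperbolic representative. For $n=3$ this is a realization
problem for Bloch invariants and $\eta$-invariants.

\end{document}
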